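\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thmI}{Theorem}
\newtheorem{corI}[thmI]{Corollary}
\newtheorem{quest}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defI}{Definition}
\newtheorem{exI}{Example}
\newtheorem{setting}[thm]{Setting}

\newcommand{\CC}{\mathbf C}\newcommand{\QQ}{\mathbf Q}
\newcommand{\PP}{\mathbf P}\newcommand{\LL}{\mathbf L}
\newcommand{\sC}{\mathscr C}\newcommand{\sV}{\mathscr V}
\newcommand{\sX}{\mathscr X}\newcommand{\sY}{\mathscr Y}
\newcommand{\sS}{\mathscr S}\newcommand{\sW}{\mathscr W}
\newcommand{\sM}{\mathsf M}\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Eff}{Eff}
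\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Log}{Log}\DeclareMathOperator{\Exp}{Exp}

\begin{document}

\title{Motivic equidistribution of free curves on Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the motivic Batyrev--Manin--Peyre principle for free curves, with equidistribution and in the weight topology, for a class of Fano varieties over the function field of a complex curve. The genus and the bad fibres are arbitrary. The class is defined in every dimension, by a condition on rational curves of small degree and a condition on covers. It contains all del Pezzo surfaces and all Fano threefolds without a cone of lines, in particular all cubic threefolds and the general quartic threefold.

The result follows from a theorem of Segal type: with arbitrary prescribed jets, the space of sufficiently free sections has the rational homology of the space of continuous sections, in a range growing with the multidegree.
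\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Peyre asked whether the normalised classes of the spaces of curves on a Fano variety converge in a completed ring of varieties \cite{Pey21}. Faisant \cite{Fai} extended the question to sections of Fano fibrations and described the expected limit by means of Bilu's motivic Euler products \cite{Bil}. He also formulated the stronger property of equidistribution, in which local conditions are imposed on the sections.

The known cases rest on a group action, an explicit torsor, or an equation in many variables. In this article we give a method which needs none of these.

\subsection*{Framework}
Let $\sC$ be a smooth projective connected complex curve of genus $g$. Let $V$ be a smooth Fano variety over $\CC(\sC)$, of dimension $n\ge1$ and Picard rank $r$. Following \cite{Fai}, we assume that $\Pic(V)=\Pic(\overline V)$ and that the Brauer group of $\overline V$ is trivial.

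We fix a model $\sV\to\sC$ with smooth projective total space, and extensions to $\sV$ of a basis of $\Pic(V)$. Every section then has a multidegree $\delta\in\Pic(V)^\vee$. For $\delta\in\Eff(V)^\vee$, let $d(\delta)$ be its distance to the boundary of this cone. A statement holds for \emph{deep} $\delta$ if it holds as soon as $d(\delta)$ is large enough.

\subsubsection*{The expected limit}
Let $\Sigma\subset\sC$ be a non-empty finite set outside which $\sV$ is smooth over $\sC$ and the chosen model of $\omega_V^{-1}$ is the relative anticanonical bundle. Let $W=\prod_{p\in\Sigma}W_p$, where $W_p$ is a constructible set of formal sections at $p$. The motivic Tamagawa number is
\[
\tau(\sV\mid W)=\LL^{(1-g)n}\left(\frac{[\Pic^0\sC]\LL^{-g}}{1-\LL^{-1}}\right)^{r}
\prod_{p\notin\Sigma}(1-\LL^{-1})^r\frac{[\sV_p]}{\LL^n}
\prod_{p\in\Sigma}(1-\LL^{-1})^r\mu_p(W_p).
\]
The density $\mu_p$ is additive. It equals $[W'_p]\LL^{-n\ell_p-\epsilon_p}$ if $W_p$ is defined by a set $W'_p$ of jets of length $\ell_p$ in the smooth locus, on which the chosen anticanonical degree locally exceeds the relative one by $\epsilon_p$. The product converges in the completion $\widehat{\mathscr M}^{\,w}_\CC$ of the localised ring of varieties for the weight of the Hodge realisation \cite[\S3]{Fai}.

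\begin{quest}[\cite{Fai}]\label{q}
Does $[\Hom^\delta_\sC(\sC,\sV\mid W)]\LL^{-\delta\cdot\omega_V^{-1}}$ tend to $\tau(\sV\mid W)$ as $d(\delta)\to\infty$, once the accumulating sections are removed?
\end{quest}

\begin{exI}
Convergence is known for split toric varieties \cite{Bou,BDH,Fai}, for compactifications of vector groups \cite{Bil,Fai2}, for hypersurfaces whose dimension is exponential in their degree \cite{BB,Bur}, and for split quintic del Pezzo surfaces \cite{BFG}.
\end{exI}

\begin{exI}
In \cite{Fai} one removes the sections lying in a proper closed subset of $V$. This is not enough for a cubic threefold. The multiple covers of lines form a second component, which has the expected dimension and meets every open set.
\end{exI}

We therefore use Peyre's notion of freeness \cite{Pey17}. A section $s$ is \emph{$m$-free} if the minimal slope of $s^*T_{\sV/\sC}$ is at least $m$.

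\subsubsection*{Tame Fano varieties}
On a Fano variety $X$ over an algebraically closed field of characteristic zero, \emph{degree} means anticanonical degree, and a \emph{line} is a rational curve of degree one. A \emph{tree} is a non-constant stable map of genus zero. Let $R_\gamma(z)$ be the union of the trees of degree $\gamma$ through $z\in X$. Let $R'_\gamma(z)$ be the union of those having at least two non-constant components.

\begin{defI}
The variety $X$ is \emph{tame} if the following two conditions hold.
\begin{itemize}
\item[(T1)] There is a dense open set $X^\circ$ such that, for all $\gamma$,
\[
\dim R_\gamma(z)\cap X^\circ\le\gamma-1\quad(z\in X),\qquad
\dim R'_\gamma(z)\cap X^\circ\le\gamma-2\quad(z\in X^\circ).
\]
\item[(T2)] For every dominant generically finite morphism $Y\to X$ of degree at least two, with $Y$ smooth and projective, the ramification divisor has positive Iitaka dimension.
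\end{itemize}
\end{defI}

Condition (T1) only concerns curves of degree at most $n+1$. Both conditions allow accumulating subvarieties, and dominant accumulating families as in the example above.

\subsection*{Main results and structure of the paper}

\begin{thmI}\label{A}
Assume that $\overline V$ is tame. There is $\varepsilon>0$ with the following property. For every $W$ and every function $m(\delta)\le\varepsilon d(\delta)$ tending to infinity with $d(\delta)$,
\[
\bigl[\Hom^\delta_\sC(\sC,\sV\mid W)^{m(\delta)\text{-free}}\bigr]\,\LL^{-\delta\cdot\omega_V^{-1}}
\longrightarrow\tau(\sV\mid W)
\]
in $\widehat{\mathscr M}^{\,w}_\CC$ as $d(\delta)\to\infty$.
\end{thmI}

\begin{corI}\label{B}
The conclusion of Theorem \ref{A} holds if $\overline V$ is a del Pezzo surface, a Fano threefold with finitely many lines through each point, or a product of such varieties.
\end{corI}

This covers all threefolds of index at least two, such as cubics and quartic double solids, since they have no curve of degree one. It covers the quartic threefolds without Eckardt point. It also covers all prime Fano threefolds of genus at least four: there a cone of lines would be a surface of degree at most three, which the Picard group excludes.

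For the topological statement, let $\sS$ be an effective divisor with support $\Sigma$, and let $\varphi$ be a section over $\sS$ of the smooth locus of $\sV\to\sC$. Write $M_\delta(\varphi)$ for the space of sections of multidegree $\delta$ extending $\varphi$, and $M^m_\delta(\varphi)$ for its $m$-free part. Write $\Gamma_\delta(\varphi)$ for the space of continuous sections of the smooth locus which have multidegree $\delta$ and agree with $\varphi$ at the points of $\Sigma$. By obstruction theory, $\Gamma_\delta(\varphi)$ is non-empty and connected.

\begin{thmI}\label{C}
Assume that $\overline V$ is tame. There is $\varepsilon>0$ such that, for all $\sS$ and $i$, there is $m_0$ with the following property. For deep $\delta$, all $\varphi$ and all $m_0\le m\le\varepsilon d(\delta)$, the map
\[
H_q(M^m_\delta(\varphi),\QQ)\longrightarrow H_q(\Gamma_\delta(\varphi),\QQ)
\]
is an isomorphism for $q\le i$.
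\end{thmI}

We do not settle Question \ref{q} for every Fano variety. Threefolds containing a cone of lines are left open, and we obtain no explicit rate of convergence.

\subsubsection*{Earlier work and sources of the method}
Theorem \ref{C} is of the kind proved by Segal for $\PP^n$ \cite{Seg} and proposed more generally by Cohen, Jones and Segal \cite{CJS}. For rational curves on del Pezzo surfaces of degrees five and four, see \cite{DT,DLTT}.

Beraldo \cite{Ber} proved the comparison for spheres in any rationally connected variety, after an infinite stabilisation. Section \ref{s4} is a homological version of his theorem for fibrations. It uses Gournay's grafting \cite{Gou}, as developed in \cite{DGX,HW}. The double covers and the auxiliary parameters used in that section also appear in \cite{Ber}. Our main work is to pass from the stable limit to a given multidegree.

Other ingredients have the following precedents. Breaking off a large rational curve at a general point is the subject of \cite{JLR}. Breaking free curves on threefolds into free curves is due to \cite{BLRT}, and non-free sections are studied in \cite{LRT}. Viewing homology as a module over a ring of components comes from \cite{EVW}. The computation of the limit is modelled on \cite{GL}.

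\subsubsection*{Structure}
Section \ref{s1} reduces the problem to sections over $\PP^1$ passing through $k$ general points. Section \ref{s2} shows that every subvariety of bounded codimension in a large space of rational curves breaks off small curves at general points.

Section \ref{s3} is the central step. It turns this statement into the vanishing, in degrees less than $k$, of the cohomology relative to the locus where a small curve has broken off. The obstructed part of the boundary is handled by a vector field, without being described.

Section \ref{s4} computes the stable homology. Section \ref{s5} proves finite generation and Theorem \ref{C}. Section \ref{s6} deduces Theorem \ref{A}.

\subsubsection*{Convention}
Homology has rational coefficients, so we do not distinguish Deligne--Mumford stacks from their coarse spaces. Standard facts on free rational curves and on smoothing trees are taken from \cite[II.3, II.7, IV.3]{Kol}.

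\section{Models and spaces of sections}\label{s1}

\subsection{Examples of tame varieties}
The next proposition reduces Corollary \ref{B} to Theorem \ref{A}.

\begin{prop}\label{tame}
A Fano variety of dimension at most three with finitely many lines through each point is tame. A product of tame varieties is tame.
\end{prop}

\begin{proof}
Choose $X^\circ$ so that the rational curves of degree at most $n+1$ meeting it are free. Free curves have degree $\gamma\ge2$, and those through any given point form a family of pure dimension $\gamma-2$.

For the first inequality of (T1) we may assume $\gamma\le3$. The only reducible trees meeting $X^\circ$ then consist of a line and a free curve of degree two. The latter passes through $z$ or meets one of the finitely many lines through $z$. These curves sweep out at most a surface.

For the second inequality we may assume $\gamma\le4$. Two points of $X^\circ$ on a reducible tree lie on one free component of degree less than $\gamma$, unless $\gamma=4$ and the tree consists of two free curves of degree two. In both cases the bound holds.

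Condition (T2) says that there is no adjoint rigid $a$-cover. This is clear for $\PP^1$. It is \cite[Theorem 6.2]{LT} for surfaces, and is proved in \cite[\S5]{BLRT} for threefolds.

For a product, (T1) follows by projecting trees to the factors. Let $Y\to X_1\times X_2$ have degree at least two and ramification divisor $R$. The target is simply connected, so there is a branch divisor, which meets (say) the general fibre $X_1\times\{x_2\}$. Hence $R$ has positive Iitaka dimension on the components of the general fibre of $Y\to X_2$. Since $R-K_{Y/X_2}$ is nef, $R$ has positive numerical dimension by the addition theorem \cite[V.4.1]{Nak}. Since $R-K_Y$ is nef and big, its numerical and Iitaka dimensions agree \cite{BCHM}.
\end{proof}

\subsection{Two topological lemmas}
For a submersion $f$ of manifolds, put $f_\sharp\QQ=Rf_!f^!\QQ$. Its stalks compute the homology of the fibres.

\begin{lem}\label{fib}
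Let $E'\to E$ be a map over a manifold $K$, where each of $E'$, $E$ is a submersion or a fibration over $K$. If the relative homology of every fibre vanishes in degrees $<i$, then so does $H_*(E,E')$.

Suppose moreover that $K$ is an irreducible variety and that the relative homology sheaf in degree $i$ is constructible and generically zero. Then $H_i(E,E')=0$.
\end{lem}

\begin{proof}
The relative homology sheaves $\cH_b$ give a spectral sequence
\[
H_c^{\dim_{\mathbf R}K-a}(K,\cH_b\otimes\mathrm{or}_K)\Rightarrow H_{a+b}(E,E').
\]
It has $a\ge0$, and the term $a=0$ vanishes for a sheaf supported on a proper subvariety.
\end{proof}

Let $E\to S$ be a submersion from a connected oriented manifold to an oriented surface. Let $\Conf_u(E)$ be the space of unordered $u$-tuples in $E$ with distinct images in $S$.

\begin{lem}\label{conf}
\begin{enumerate}
\item Let $U_1,\dots,U_L\subset E$ be non-empty and open. The open set of configurations meeting every $U_l$ has the homology of $\Conf_u(E)$ in degrees $<u/2-L-1$.
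\item Suppose that $E\to S$ is a fibre bundle, trivial near a puncture of $S$. Adding a point near the puncture, with any label, induces an isomorphism $H_q(\Conf_{u-1}(E))\to H_q(\Conf_u(E))$ for $q<u/2-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A\subset E$ be closed. The compactly supported cohomology of the ordered configuration space of $A$ is the abutment of a spectral sequence indexed by the partitions of $\{1,\dots,u\}$ \cite{Tot,Pet}. A block of size $b$ contributes the factor $H^*_c(A\times_S\dots\times_SA)$, tensored with a vector space placed in degree $b-1$.

Let $D=\dim E$. A block of size $b\ge2$ contributes in degrees at most $bD-(b-1)$. If $A\neq E$, a block of size one contributes in degrees at most $D-1$, because $E$ is connected. In that case $H_c^{uD-q}(\Conf_u(A))=0$ for $q<u/2$. Mayer--Vietoris and Poincar\'e duality give (1).

For (2), take $A=E$, dualise and pass to coinvariants. The first page becomes the part of weight $u$ in a free graded commutative algebra. One generator, the class of a point of $E$, has weight one and degree zero. Every other generator has degree at least half its weight. Adding a point is realised by an open embedding, and acts on this page as multiplication by the first generator. This is bijective in degrees $<u/2$.
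\end{proof}

\subsection{Reduction to the projective line}
In Theorem \ref{C} we may enlarge $\sS$. Indeed, restriction to a larger divisor is smooth on the $m$-free locus for large $m$, and Lemma \ref{fib} applies.

Choose a finite map $\psi:\sC\to\PP^1$, and take for $\sS$ the pull-back of a divisor containing the branch points. The Weil restriction along $\psi$ of the smooth locus of $\sV$ is smooth over $\PP^1$, and has the same sections and jets. Its geometric generic fibre is a product of tame varieties. The Picard group and the effective cone of the generic fibre are unchanged. So are the weak homotopy types of the spaces $\Gamma_\delta(\varphi)$, since one may fix the sections near $\Sigma$.

The bundle $s^*T$ is replaced by $\psi_*s^*T$. This divides the minimal slope by $\deg\psi$, up to a bounded error. Proposition \ref{free} will show that such a change of $m$ is harmless. After compactifying, it is enough to prove Theorem \ref{C} in the following setting.

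\begin{setting}\label{set}
The morphism $\sX\to\PP^1$ has smooth projective total space and geometrically tame generic fibre $V$, of dimension $n$. The monodromy may act non-trivially on $H_2$ of the fibres, but the group of coinvariants is $\Pic(V)^\vee$. We fix a very ample divisor $H$ equal to $-\kappa K_{\sX/\PP^1}$ up to a vertical divisor. The divisor $\sS$ has degree $\ell$, and its support $\Sigma$ contains $\infty$. We take $\Sigma$ large enough for the generic choices made below to be valid in every fibre outside $\Sigma$.
\end{setting}

We keep this setting until the end of Section \ref{s5}.

\subsection{Small curves and general points}
A tree in a fibre is \emph{small} if its degree is at most $n+1$. Choose the complement $\sX^\circ$ of a divisor containing the fibres over $\Sigma$, so that:
\begin{itemize}
\item (T1) holds fibrewise with this open set;
\item the small rational curves meeting $\sX^\circ$ are free;
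\item the space $\sW$ of small maps $g:\PP^1\to\sX$ with $g(0)\in\sX^\circ$ is a topological fibre bundle over $\sX^\circ$.
\end{itemize}
The connected components $\sW_a$ of $\sW$ are called \emph{types}. Each has a class in $\Eff(V)^\vee$. A set of types is \emph{interior} if their classes lie in no proper face of this cone.

\begin{lem}\label{connect}
Let $A$ be an interior set of types. In a general fibre $X$, two general points are joined by a chain of general curves of types in $A$. Such a chain smooths to a very free curve.
\end{lem}

\begin{proof}
Let $X\dashrightarrow B$ be the quotient by these families \cite[IV.4.13]{Kol}. Suppose $\dim B>0$, and let $D$ be the polar divisor on $X$ of a non-constant function from $B$. General free curves avoid the base locus of this function, so $D$ has degree zero on all curves of types in $A$. The sum of the monodromy conjugates of $D$ is a non-zero effective class on $V$ with the same property. This is a contradiction, so $B$ is a point. The last assertion is standard.
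\end{proof}

Fix distinct points $q_1,\dots,q_k\notin\Sigma$. Given $\varphi$, let $\Bbbk$ be a countable algebraically closed field of definition for $\varphi$, the $q_j$ and all fixed data. A point of a $\Bbbk$-variety is \emph{general} if it is generic over $\Bbbk$.

Let $y=(y_j)\in\prod_j\sX_{q_j}$ be general, and let $M_\delta\subset M_\delta(\varphi)$ be the space of sections through the $y_j$. Every $s\in M_\delta$ satisfies $H^1(s^*T_{\sX/\PP^1}(-\sS-\sum q_j))=0$. Indeed, by generic smoothness the sections of $s^*T(-\sS)$ take arbitrary values at the $q_j$, and the base is $\PP^1$. Hence $M_\delta$ is smooth, of dimension
\[
N=\delta\cdot\omega_V^{-1}-n(\ell+k)+O(1).
\]
\emph{All constants below are independent of $\varphi$ and $y$.}

The components of the fibres of $\sW$ form a finite \'etale cover of $\sX^\circ$. A section $s$ has \emph{full monodromy} if $\pi_1(s^{-1}(\sX^\circ))$ surjects onto the monodromy group of this cover. This is an open condition. It implies that every $s^*\sW_a$ is connected.

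\begin{lem}\label{mono}
Given $c$ and $\sS$, for $k$ large the sections without full monodromy have codimension at least $c$ in every $M_\delta$.
\end{lem}

\begin{proof}
Such a section lifts to a section $\tilde s$ of one of finitely many intermediate covers of degree at least two, with geometrically irreducible generic fibre. Let $\sY\to\sX$ be a smooth projective model of it, with ramification divisor $R$. By (T2) there is a rational function $h$ on $\sY$, non-constant on the fibres, whose poles are bounded by $bR$ plus a vertical divisor, for some $b$.

The function $h\circ\tilde s$ takes algebraically independent values at the $q_j$, so its degree is at least $(k-1)/2$. Thus $bR\cdot\tilde s\ge(k-1)/2-O(1)$. On the other hand, the sections of $\sY$ through the same $k$ general points as $\tilde s$ form near $\tilde s$ a family of dimension $N+n\ell-R\cdot\tilde s$.
\end{proof}

\subsection{Nodal curves and stabilisation}
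Let $\overline M_\delta$ be the closure of $M_\delta$ in the space of stable maps with $k$ marked points. A node is \emph{small} if it cuts off a small tree with no marked point. Let $M^+_\delta\subset\overline M_\delta$ be the open set where all nodes are small and map to $\sX^\circ$. These stable maps are unobstructed. So $M^+_\delta$ is smooth, and the nodal curves form a divisor with normal crossings.

Consider the real oriented blow-up along this divisor, which records the argument of the smoothing parameter at each node. Let $\sM^{[p]}_\delta$ be the space of points of this blow-up together with $p$ distinct ordered nodes. It is an orbifold with corners, and its boundary $\partial$ is the locus where there is a further node. It is homotopy equivalent to its interior, which is a torus bundle over a smooth stack of dimension $N-p$. In particular $\sM^{[0]}_\delta\simeq M_\delta$.

Let $\iota$ be the inclusion of the interior. There is a resolution
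\begin{equation}\label{res}
0\to\iota_!\QQ\to\mathcal Q^0\to\mathcal Q^1\to\cdots,
\end{equation}
where $\mathcal Q^u$ is the alternating part of the direct image of $\QQ$ from $\sM_\delta^{[p+u]}$.

Let $\cB$ be the set of components of the space of based maps from $\PP^1$ to $(\sX_{q_1},y_1)$. All these maps are free. Attaching two of them to a constant component carrying the base point, and smoothing, makes $\cB$ a commutative monoid.

In the same way, attaching $b\in\cB$ at the first marked point and smoothing the two new nodes gives maps
\[
\sigma_b:\sM^{[p]}_\delta\longrightarrow\sM^{[p]}_{\delta+[b]},
\]
compatible with forgetting nodes. They satisfy $\sigma_b\sigma_{b'}=\sigma_{b+b'}$ on homology. Inserting the sphere $b$ gives corresponding maps on spaces of continuous sections, and these are homotopy equivalences. A \emph{word} is a sum of elements of $\cB$ represented by small curves.

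\section{Breaking off small curves}\label{s2}

\subsection{Based quasi-maps}
We use Drinfeld's spaces of based quasi-maps. Let $q\notin\Sigma$, let $X=\sX_q$, and let $y\in X$ be general. Embed $\sX$ by $H$ so that $y=(1:0:\dots:0)$.

A \emph{based quasi-map} is a tuple $P=(P_0,P_1,\dots)$ of polynomials in $w$ satisfying the equations of $X$, with $P_0$ monic of degree larger than the others. Dividing by the greatest common divisor gives the \emph{main map} $f:\PP^1\to X$, with $f(\infty)=y$. A common root $w$ is a \emph{base point}. Its \emph{value} is $f(w)$, and its \emph{degree} is its multiplicity divided by $\kappa$. Scaling $w$ gives a contracting action of $\CC^*$. A \emph{cone} is a closed irreducible invariant set of based quasi-maps.

Write a section through $y$ in the coordinate $w=\rho/(z-q)$, where $z$ is the coordinate on the base. The pair $(\rho,P)$ defines a point of a weighted projective space $\PP_q$, and this embeds the space of sections of a given $H$-degree through $y$.

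Suppose that sections converge to a stable map whose marked point over $q$ has left the section component. In $\PP_q$ the limit has $\rho=0$ and is a based quasi-map. Its main map is the marked component. The node leading to the section is $w=0$, and the other trees attached to the marked component give the other base points. In particular we get continuous maps $\overline M_\delta\to\PP_{q_j}$.

All our quasi-maps are limits of stable maps. A base point $w\neq0$ therefore comes from a tree through its value. Its degree is a positive integer, and is at least two if the value is general.

Let $S$ be a cone. Suppose that its very general member has main map $f$ and $b_{\rm gen}$ non-zero base points with general value. Then
\begin{equation}\label{dim}
\dim S\le\deg f+b_{\rm gen}.
\end{equation}
Indeed, maps through $y$ are free, so they depend on $\deg f$ parameters. A base point whose value is not general lies in the preimage under $f$ of a divisor defined over $\Bbbk$, and this preimage is finite.

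Let $Z_e$ be the closed set of limits of sections with $\rho=0$ for which the main map and the non-zero base points have total degree at most $e$. By \eqref{dim}, $\dim Z_e\le e$.

\begin{lem}\label{step}
Let $S$ be a cone of dimension greater than $n$, whose general main map is not constant. There is a cone $S'\subset S$, of codimension $u\le n$, along which the main map acquires a base point $w$ of degree $\gamma\ge u+1$.

If $\gamma=u+1$ and the value $z$ of $w$ lies in $\sX^\circ$, then the closure of the union of the main maps of $S$ contains all the curves in one component of the fibre $\sW_z$. These curves have the class lost at $w$.
\end{lem}

\begin{proof}
On the normalisation of $S$, the generic common divisor extends to a family of monic polynomials. Divide by it. Let $\widetilde S\subset S\times\mathbf A^1\times X$ be the closure of the graph of $(f,w)\mapsto f(w)$.

A general fibre of $\widetilde S$ over its image in $X$ is invariant under $\CC^*$ and has positive dimension. So the homogeneous function $P_0(w)$ vanishes on a divisor of it. Hence $\{P_0(w)=0\}$ has a component $D$, of dimension $\dim S$, which dominates the image. On $D$ all the $P_i(w)$ vanish. Let $S'$ be the closure of the image of $D$ in $S$, and let $u$ be the dimension of the fibres.

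The image of $\widetilde S$ in $X$ has $y$ in its closure. So a very general fibre of $D\to S'$ gives a subvariety of $X$ of dimension $u$ meeting $\sX^\circ$. By stable reduction with the marked point $w$, this subvariety lies in $R_\gamma(z)$. Condition (T1) gives $u\le\gamma-1$.

In the case of equality, the second part of (T1) shows that the trees through its general point are irreducible. The subvariety is thus contained in the locus swept out by one component of $\sW_z$. That locus is irreducible of dimension at most $\gamma-1$, so the two have the same closure.
\end{proof}

\subsection{Base points with general values}
Call a quasi-map \emph{$p$-good} if it has more than $p$ non-zero base points with general values and degree at most $n+1$.

\begin{prop}\label{good}
Given $c$ and $p$, for $e$ large every cone $S\subset Z_e$ of dimension at least $e-c$ contains a $p$-good point.
\end{prop}

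\begin{proof}
Let $b$ be the number of non-zero base points of the very general member, and put
\[
\Phi(S)=\deg f+b-\dim S.
\]
Then $\Phi(S)\le c$. By \eqref{dim}, $\Phi(S)\ge b-b_{\rm gen}\ge0$.

Apply Lemma \ref{step}. The base point $w$ lowers $\deg f$ by $\gamma$ and raises $b$ by at most one. Every other base point acquired by the main map lowers $\deg f$ by at least one and raises $b$ by at most one. Hence
\[
\Phi(S')-\Phi(S)\le u-\gamma+1\le0.
\]
If $\Phi(S')=\Phi(S)$, then $w$ is a new non-zero base point of degree $u+1\le n+1$. Moreover the old non-zero base points stay distinct and non-zero, and keep their degrees.

Within $(c+1)(p+c+2)$ steps there are $p+c+1$ consecutive steps leaving $\Phi$ unchanged. They produce $p+c+1$ base points of degree at most $n+1$. At most $c$ of these have a value which is not general.

For large $e$ all these steps are possible. Each lowers the dimension by at most $n$, and a cone in $Z_e$ with constant main map has dimension at most $e/2$.
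\end{proof}

\subsection{Sections of low freeness}

\begin{prop}\label{free}
There is $\varepsilon>0$, independent of $\sS$, such that the following holds for every $c$.
\begin{enumerate}
\item For $k$ large, $\delta$ deep and $m\le\varepsilon d(\delta)$, the sections which are not $m$-free have codimension at least $c$ in $M_\delta$.
\item There is $m_0$ such that $M^{m_0}_\delta(\varphi)\setminus M^m_\delta(\varphi)$ has codimension at least $c$, for $\delta$ deep, all $\varphi$ and $m\le\varepsilon d(\delta)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that an irreducible family of sections, none of them $m$-free, has codimension less than $c$. By Lemma \ref{mono} some member has full monodromy. Fix its values at $m$ further points, and take an irreducible component of the resulting subfamily through it. This component has dimension at least $N-c-nm$.

The tangent vectors to this component are sections of $s^*T(-m)$, and these generate a subsheaf of rank less than $n$. So the component sweeps out a proper subvariety $Y\subset\sX$. Its general member has full monodromy and meets the smooth locus of $Y$. Hence each $\sW_a$ is connected over every dense open subset of $Y\cap\sX^\circ$.

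Let $y'$ be a very general point of $Y$, lying over $q$. Since $Y$ contains $y_1$ and dominates $\PP^1$, the point $y'$ is generic in $\sX_q$ over $\Bbbk(q)$. We use quasi-maps based at $y'$. Put $c'=c+m+k+\ell$. In the rest of the proof, implied constants depend only on the model.

Take the closure in $\PP_q$ of the members through $y'$, and intersect it with $\rho=0$. This gives a cone of dimension $\delta\cdot\omega_V^{-1}-O(c')$ in some $Z_e$ with $e\le\delta\cdot\omega_V^{-1}+O(1)$. By \eqref{dim}, the part of the limit curve other than the main map has $H$-degree $O(c')$. Let $S$ be the closure of the set of main maps. These maps lie in $Y$, and
\[
\Psi(S):=\deg f-\dim S=O(c'),\qquad\delta-[f]=O(c').
\]

Apply Lemma \ref{step}, replace $S'$ by the closure $S''$ of its main maps, and repeat until the dimension is at most $n$. Let $\gamma'$ be the total degree of the base points other than $w$. They contribute at most $\gamma'/2$ parameters. Put $\eta=0$ if $w$ moves freely when the main map is fixed, and $\eta=1$ otherwise. Then
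\[
\Psi(S'')\le\Psi(S)-(\gamma-u-1)-\eta-\gamma'/2.
\]
Call a step \emph{neutral} if $\gamma=u+1$ and $\eta=\gamma'=0$. Since $\Psi\ge0$, the other steps lose a total degree $O(c')$, and the last main map has degree $O(c')$. Therefore $\delta$ is within $O(c')$ of the sum of the classes lost in neutral steps.

Consider a neutral step. For a general point $z$ of the new main map, Lemma \ref{step} gives a component of $\sW_z$, of some type $a$, whose curves lie in $Y$. Letting $z$ tend to $y'$, we get such a component at $y'$. By the connectedness noted above, $Y$ contains all curves of type $a$ through its general point.

If $d(\delta)$ exceeds a fixed multiple of $c'$, these types form an interior set. Lemma \ref{connect} then gives $Y=\sX$, a contradiction. This proves (1).

(2) Take $c$ disjoint sets of $k$ points, and $m_0=\ell+ck$. Evaluation at all these points is smooth on $M^{m_0}_\delta(\varphi)$. So a subvariety of codimension less than $c$ dominates $\prod_j\sX_{q_j}$ for one of the $c$ sets. Apply (1) to its very general fibre.
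\end{proof}

\section{A Lefschetz theorem for the boundary}\label{s3}

\begin{thm}\label{lef}
For every $p$, if $N$ is large enough, then $H^q(\sM^{[p]}_\delta,\partial)=0$ for $q<k$.
\end{thm}

The proof combines a local statement at nodes with general value, a lemma on products, and Artin's vanishing theorem.

\subsection{Nodes with general value}
Let $\mathcal F$ be the derived direct image of $\iota_!\QQ$ under $\sM^{[p]}_\delta\to\overline M_\delta$. Its cohomology is $H^*(\sM^{[p]}_\delta,\partial)$.

\begin{lem}\label{node}
Suppose that $x\in\overline M_\delta$ has more than $p$ small nodes mapping to general points of $\sX_{q_j}$. Then $\mathcal F_x=0$.
\end{lem}

The stable map $x$ may be obstructed, and $\overline M_\delta$ may be singular at $x$. We use the fact that infinitesimal deformations can be multiplied by functions on the curve.

\begin{proof}
\emph{Coordinates.} Choose projective coordinates whose hyperplanes meet $x$ transversally, at distinct unmarked smooth points. Mark these points as well. Near $x$, a stable map is determined by its stable marked curve and the image of the first marked point \cite{FP}. We work in this chart. Let $t_\mu$ be the smoothing parameter of a node $\mu$ of $x$.

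Near $x$, the space $\sM^{[p]}_\delta$ is a disjoint union indexed by $p$-tuples of nodes. Fix a tuple, and choose a node $\nu$ as in the statement which is not in it.

On the nearby curves choose functions $a,b$ of degree one with $ab=t$, where $t$ is a smoothing parameter for $\nu$. We take $a$ to be a coordinate on the branch of $\nu$ on the side of the section, and $b$ a coordinate on the other branch. Their poles are chosen away from the special points. Call a marking \emph{inner} if it lies on the small tree, and \emph{outer} otherwise. Outer markings have coordinates $a_l$ which are units. Inner markings have coordinates $a_l=t\omega_l$, with $\omega_l$ a unit.

\emph{Logarithmic vector fields.} Let $y$ vary, so that the unobstructed spaces $M_\delta\subset M^+_\delta$ and their closure become $\Bbbk$-varieties over $\prod_j\sX_{q_j}$. Resolve the closure over $\Bbbk$, without changing $M_\delta^+$, so that the complements of $M_\delta$ and $M^+_\delta$ are divisors with simple normal crossings. Let $\tilde x$ be a point above $x$, and let $\theta$ be a logarithmic vector field near $\tilde x$. The functions $t$ and $a_l-a_{l'}$ vanish only on the boundary, so
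\begin{equation}\label{lip}
\theta(t)=O(t),\qquad\theta(a_l-a_{l'})=O(a_l-a_{l'}).
\end{equation}

The stratum through $\tilde x$ is defined over $\Bbbk$. By generic smoothness, its evaluation map to $\prod_j\sX_{q_j}$ is submersive at $\tilde x$. So is its evaluation at $\nu$, with values in $\sX_{q_j}$.

On the neck $ab=t$, describe the universal map $f$ by vertical coordinates $g_1,\dots,g_n$ and by $g_0=\log(z-q_j)$. There $z-q_j$ is a unit times a non-constant monomial in the boundary equations. We can therefore find logarithmic fields $\theta_0,\dots,\theta_n$ such that the matrix $(\theta_ig_l)$ is invertible at the node. Derivatives are taken with $a$ fixed, and they are holomorphic on the neck by \eqref{lip}.

\emph{A new vector field.} On a smooth curve near $\tilde x$, the field $\theta_i$ gives a section $v_i$ of $f^*T_\sX$. On the neck we have
\[
f_*(a\partial_a)=\sum_ic_iv_i,
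\]
with $c_i$ holomorphic and in the ideal $(a,b)$. On the divisor $a=b$, Weierstrass division gives $c_i=\alpha_ia+\beta_it$, with $\alpha_i,\beta_i$ holomorphic near $\tilde x$. It follows that
\[
v=\frac{f_*(a\partial_a)-\sum_i(\alpha_ia+\beta_it)v_i}{a^2-t}
\]
is a regular section of $f^*T_\sX$. Its normal component vanishes on $\sS$. So it defines a holomorphic vector field $\xi$ on the locus of smooth curves near $\tilde x$.

The velocity of a marking depends linearly on the value of $v$ there. For $\xi$ it equals
\[
\dot a_l=-\frac{a_l+\sum_i(\alpha_ia_l+\beta_it)\,\theta_i(a_l)}{a_l^2-t}.
\]
For an inner marking this reads
\[
\dot a_l=\frac{\omega_l+\sum_i(\alpha_i\omega_l+\beta_i)\,\theta_i(a_l)}{1-t\omega_l^2},
\qquad\text{with }\theta_i(a_l)=O(t).
\]
By \eqref{lip}, the quotient $(\dot a_l-\dot a_{l'})/(a_l-a_{l'})$ is $1/t+O(1)$ if both markings are inner, and $O(1)$ otherwise. The logarithmic differentials of cross-ratios generate the logarithmic cotangent bundle of the moduli space of marked curves. Hence $\xi$ is bounded on that moduli space, and
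\begin{equation}\label{xi}
\xi(t)=1+O(t),\qquad\xi(t_\mu)=O(t_\mu)\quad(\mu\ne\nu).
\end{equation}

The functions $\phi_i=-(\alpha_ia+\beta_it)/(a^2-t)$ are bounded at all markings. Under $\xi$, the image of a marking moves as it does under $\sum\phi_i(a_l)\theta_i$. In particular $y$ moves at bounded speed. Subtracting a bounded logarithmic field, we arrange that $\xi$ fixes $y$. This preserves \eqref{xi}. Being bounded, $\xi$ extends holomorphically to $M^+_\delta$.

Let $\mu\ne\nu$ be a small node, and let $F$ be a local equation of $\sX\setminus\sX^\circ$, evaluated at $\mu$. On the divisor $t_\mu=0$, the $\phi_i$ are constant on the side of $\mu$ not containing $\nu$. The formulas above show that $\xi$ acts on the cross-ratios and the marked images of that side as a bounded combination of logarithmic fields does. These data determine the stable map on that side, and hence determine $F$. Thus
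\begin{equation}\label{xiF}
\xi(F)=O(F)\quad\text{on }\{t_\mu=0\}.
\end{equation}

\emph{The flow.} Patch these fields by a partition of unity on the resolution, normalise so that $\xi(t)=1$, and return to the fixed value of $y$. From a point of $M_\delta^+$ with $t=t_0$, follow the field $-t_0\xi$ for time one. The trajectory has length $O(|t_0|)$, so $\nu$ stays in $\sX^\circ$. By \eqref{xi}, no other node appears or disappears. By \eqref{xiF}, no node leaves $\sX^\circ$. So the trajectory stays in $M_\delta^+$, and it ends on $t=0$.

Lift this homotopy to the circle bundles of the $p$ chosen nodes. It deforms the part of our face over a small neighbourhood of $x$ into the boundary, inside a slightly larger neighbourhood, and it preserves the boundary. The restriction map on relative cohomology is therefore zero. Hence $\mathcal F_x=0$.
\end{proof}

\subsection{A lemma on products}

\begin{lem}\label{prod}
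Let $Y_1,\dots,Y_k$ be projective schemes of dimension at most $e+c$, each with a set of \emph{good} points. Assume that every closed subset of $Y_j$ without good points has dimension less than $e-kc$.

Let $\cP$ be a constructible complex on $\prod Y_j$, in non-negative degrees, whose stalk vanishes wherever some coordinate is good. Choose general linear sections $T_k\subset Y_k,\dots,T_1\subset Y_1$ of codimension $e$, in this order. Then
\[
H^q\bigl(\textstyle\prod Y_j,\cP\bigr)\longrightarrow H^q\bigl(\textstyle\prod T_j,\cP\bigr)
\]
is zero for $q<k$.
\end{lem}

\begin{proof}
We argue by induction, the case $k=0$ being trivial. Let $\pi$ be the projection to $B=\prod_{j>1}Y_j$. The complex $(\tau_{\ge1}R\pi_*\cP)[1]$ satisfies the hypotheses on $B$. So we can choose $T=\prod_{j>1}T_j$ such that
\begin{equation}\label{ind}
H^q(B,\tau_{\ge1}R\pi_*\cP)\longrightarrow H^q(T,\tau_{\ge1}R\pi_*\cP)
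\end{equation}
is zero for $q<k$.

For $b\in T$, a section of the sheaf $\cH^0(\cP)$ on $Y_1\times\{b\}$ has closed support without good points. As $b$ and the section vary, these supports cover a constructible subset of $Y_1$. Its dimension is less than $e-kc+\dim T\le e$. A general $T_1$ avoids it.

Over $T$, the restriction map $R\pi_*\cP\to R\pi_*(\cP|_{T_1\times B})$ is then zero on $\cH^0$. Its target is in non-negative degrees, so it factors through $\tau_{\ge1}R\pi_*\cP$. The map of the lemma therefore factors through \eqref{ind}.
\end{proof}

\subsection{Proof of Theorem \ref{lef}}
Let $\cP$ be the direct image of $\mathcal F$ on $\prod_j\PP_{q_j}$. By Lemma \ref{node} and proper base change, its stalk vanishes wherever some coordinate has $\rho_j=0$ and is $p$-good.

For $u\le k$, let $\cP^u$ be the direct image of the term $\mathcal Q^u$ of \eqref{res}. It is a summand of the direct image of $\QQ$ from a torus bundle over a smooth stack of dimension $N-p-u$. The map from this stack to each $\PP_{q_j}$ has fibres of bounded dimension, because it remembers the section component.

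Hence the direct image of $\cP^u$ on any non-empty partial product lies in perverse degrees at least $N-c_1$, with $c_1$ independent of $\delta$. By generic base change, this remains true after cutting by a general hyperplane from any factor, with $N$ lowered by one.

Let $e$ be the largest integer with $N-ke\ge c_1+2k+2$. Let $\Lambda_j\subset\PP_{q_j}$ be general linear sections of codimension $e$, and put $\Lambda=\prod\Lambda_j$. We apply Artin's vanishing theorem \cite[\S4.1]{BBD} in two ways.
\begin{itemize}
\item Applied to one hyperplane at a time, it shows that restriction to $\Lambda$ preserves the cohomology of $\cP^u$ in degrees at most $k$.
\item For non-empty $J$, the locus where $\rho_j\ne0$ for all $j\in J$ is the preimage of an affine open set of $\prod_{j\in J}\Lambda_j$. The compactly supported cohomology of $\cP^u$ on it vanishes in degrees less than $2k+2$.
\end{itemize}
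Let $\Lambda^0\subset\Lambda$ be the locus where all the $\rho_j$ vanish. By Mayer--Vietoris and the resolution \eqref{res}, the map
\begin{equation}\label{restr}
H^q(\sM^{[p]}_\delta,\partial)\longrightarrow H^q(\Lambda^0,\cP)
\end{equation}
is bijective for $q<k$.

Consider a stable map whose image lies in $\Lambda^0$. Let $e_j$ be the least integer such that its $j$-th image lies in $\PP(Z_{e_j})$. Since $\dim\PP(Z_e)<e$, the space $\Lambda_j$ avoids $\PP(Z_e)$, and so $e_j>e$.

The $e_j$ are the degrees of disjoint parts of the curve, and $H$ is ample. Hence $\sum e_j\le N+O(1)$. It follows that $e_j\le e+c_2$ for all $j$, with $c_2$ independent of $\delta$.

So the support of $\cP$ on $\Lambda^0$ lies in $\prod Y_j$, where $Y_j=\PP(Z_{e+c_2})$. Thus \eqref{restr} factors through the restriction map of Lemma \ref{prod}, with $T_j=Y_j\cap\Lambda_j$. For large $N$, Proposition \ref{good} supplies the hypothesis of that lemma. The map \eqref{restr} is therefore both bijective and zero. \qed

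\section{Grafting and the stable homology}\label{s4}

\subsection{The comparison after stabilisation}
We need the following statement for non-proper targets too.

\begin{prop}\label{graft}
Let $Y\to\PP^1$ be smooth, with $Y$ irreducible and quasi-projective. Prescribe jets over a finite set $\Sigma_1$, with value $y_1$ at a point $q_1\in\Sigma_1$. Let $M$ be the space of holomorphic sections with these jets, and assume that they are all unobstructed. Let $\Gamma$ be the space of continuous sections with the same values on $\Sigma_1$.

Let $\sW_G$ be a component of the space of very free maps to the fibres. Assume that its evaluation at $0$ is onto over $\PP^1\setminus\Sigma_1$, and has non-empty connected fibres over a Zariski neighbourhood $Y^\circ$ of $y_1$. Let $G$ be its fibre at $y_1$. Then
\[
H_*(M)[\sigma_G^{-1}]\longrightarrow H_*(\Gamma)
\]
is an isomorphism.
\end{prop}

\begin{proof}
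By Thom's theorem, it suffices to consider a map $s:(K,\partial K)\to(\Gamma,M)$ from a compact oriented manifold, and to show two things for some $j$:
\begin{enumerate}
\item[(i)] if $\partial K=\varnothing$, then $\sigma_G^j[s]$ comes from $M$;
\item[(ii)] $\sigma_G^j[s|_{\partial K}]=0$ in $H_*(M)$.
\end{enumerate}
Choose the coordinate $z$ so that $\infty\in\Sigma_1$. After a homotopy relative to $\partial K$, the sections are smooth, and are holomorphic with the prescribed jets outside a compact region $\Omega\subset\CC\setminus\Sigma_1$. By jet transversality we may also assume that each of them maps a dense set into $Y^\circ$.

\emph{Step 1: placing the labels.} For each section, the pull-back of $\sW_G$ to $\CC\setminus\Sigma_1$ is a surjective submersion with connected fibres over a dense set. It is therefore connected. On a small disc close to $q_1$, all sections are near $y_1$. There a local section of $\sW_G$ provides labels for the whole family; call them the \emph{home} labels.

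Choose a relatively compact open subset $E$ of the pull-back of $\sW_G$ to $K\times(\CC\setminus\Sigma_1)$ which contains the home labels, covers $K\times\Omega$, and has connected fibres over $K$. It is enough to take a large relatively compact open set, and in each fibre the component of the home labels.

Let $g$ be a label at $z_0$. The summands of the tangent bundle along the double cover $g(\zeta^2)$ have degree at least two, so its $1$-jet at $0$ deforms freely. Use fibre coordinates $x\in\CC^n$ near $s(z_0)$. We get a holomorphic family of rational curves $\Theta(\zeta;z,x,\xi)$ in the fibres of $Y$, deforming this double cover, with
\[
\Theta=x+\zeta\xi+O(\zeta^2).
\]
The charts and the families can be chosen to depend continuously on the label, as local sections of a holomorphic submersion. By rescaling $\zeta$ we let $\xi$ range over as large a ball as we wish. Choose $\epsilon>0$ so that, for all labels in $E$, the family is defined near the graph of $s$ over $|z-z_0|\le\epsilon$, and this disc avoids $\Sigma_1$.

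Cover $\Omega$ by finitely many open sets of diameter less than $\epsilon$ which meet $\Omega$. Consider the fibrewise configuration space $\Conf_u(E/K)$. It has a section given by $u$ home labels. By Lemmas \ref{conf}(1) and \ref{fib}, for large $u$ a multiple of this section is bordant to a family $(K',\partial K')$ of configurations meeting every set of the cover. The boundary part of the bordism lies over $\partial K$.

\emph{Step 2: the grafted sections.} For a configuration $(z_l)$, let $D_l$ be the Voronoi cell of $z_l$, intersected with the disc of radius $\epsilon$ around $z_l$. These convex sets vary continuously. Over $K'$ they cover $\Omega$. Let $D'_l$ be $D_l$ shrunk by a factor $1-\eta$.

Fix a partition of the unit disc into $L$ pieces of size about $L^{-1/2}$, with well-separated interior centres. Transport it radially to $D'_l$. This gives centres $z_{li}$ and areas $\pi c_{li}>0$. Let $Z$ be the union of the discs of radius $L^{-3/4}$ about the centres. Let $\chi$ be a Lipschitz cut-off, equal to one on $D'_l$ and to zero near $\partial D_l$. On $D_l$ put
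\[
\zeta(z)=\chi(z)\left(\sum_i\frac{c_{li}}{z-z_{li}}-\frac1\pi\int_{D'_l\setminus Z}\frac{dA(z')}{z-z'}\right).
\]
This function is meromorphic on $Z$, and $\bar\partial\zeta=-1$ on $D'_l\setminus Z$. The sum is a Riemann sum for the integral. So, as $L\to\infty$, the bracket tends to zero off $Z$, uniformly over $K'$.

Let $x$ be a section near $s$, and let $\xi$ be a function on each cell which is constant on the discs of $Z$. Define
\[
f(z)=\Theta_l(\zeta(z);z,x(z),\xi(z))
\]
on $D_l$, and $f=x$ outside the cells. We take $\xi=\bar\partial s+\lambda$, modified to be constant on the discs of $Z$ while keeping its gradient bounded. Here $\lambda$ ranges over a finite-dimensional space of smooth forms supported in $\Omega$.

The section $f$ is holomorphic provided that $\bar\partial x=0$ on $Z$ and outside the cells, and that
\[
\bar\partial x=-(\partial_x\Theta)^{-1}\bigl(\partial_\zeta\Theta\,\bar\partial\zeta+\partial_\xi\Theta\,\bar\partial\xi\bigr)
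\quad\text{on }D_l\setminus Z.
\]

\emph{Step 3: solving the equation.} Off $Z$ we have $\partial_x\Theta=1+O(\zeta)$, $\partial_\zeta\Theta=\xi+O(\zeta)$ and $\partial_\xi\Theta=O(\zeta)$. So in the charts of the cells the equation is
\[
\bar\partial(x-s)=\lambda+\mathcal E(x,\lambda).
\]
The error $\mathcal E$ tends to zero in $L^4$ as $L\to\infty$ and then $\eta\to0$. It is holomorphic in $(x,\lambda)$ and involves no derivative of $x$. By Cauchy's estimates, its derivative tends to zero as well.

We solve for $x$ in $W^{1,4}$, imposing the jets by passing to the corresponding dilatation of $Y$. For $\mathcal E=0$, the pair $(s,0)$ is a solution. The linearisation in $x$ is a Cauchy--Riemann operator with bounded coefficients. By unique continuation and compactness of $K'$, the forms $\lambda$ can be chosen to span its cokernel.

Over $\partial K'$ the operator is already onto, since the sections are unobstructed. Choose a continuous family of right inverses whose $\lambda$-component vanishes over $\partial K'$. The implicit function theorem gives a continuous family $f:K'\to M$, with $x$ close to $s$, and with $\xi=0$ over $\partial K'$.

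\emph{Step 4: the homotopies.} Deform $x$ to $s$ and $\xi$ to $0$, and then shrink $\zeta$. This shows that $f$ is homotopic in $\Gamma$ to $s$ with a double cover of a curve of $\sW_G$ inserted at each $z_{li}$.

Over $\partial K'$, replace $\zeta$ by $\tau\zeta$ for $0<\tau\le1$ and solve the same equation. This is a homotopy inside $M$. As $\tau\to0$ it converges, in the real oriented blow-up of the space of unobstructed stable maps, to $s$ with the same curves attached.

These two insertion maps are defined on the whole configuration space, over $K$ and over $\partial K$ respectively. On the home section they are $\sigma_G^{2uL}$. The bordism of Step 1 now gives (i) and (ii).
\end{proof}

\subsection{Consequences}
We return to Setting \ref{set}. Every point of a smooth fibre lies on a very free curve. So finitely many components of the space of vertical very free maps cover the smooth fibres.

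Let $G\in\cB$ be the sum of all the components of their fibres at $y_1$. It is invariant under monodromy, so the corresponding $\sW_G$ has connected general fibres. Its evaluation is onto outside $\Sigma$: take one summand through the given point, attach the others at a general point of it, and smooth. Thus Proposition \ref{graft} applies to $\coprod_\delta M_\delta$ with this $G$.

\begin{cor}\label{face}
The classes of the elements of $\cB$ generate $\Pic(V)^\vee$. If $A$ is an interior set of types and $b\in\cB$, then $b+b'$ is a word with types in $A$, for some $b'\in\cB$.
\end{cor}

\begin{proof}
Put $X=\sX_{q_1}$. The first assertion is Proposition \ref{graft} in degree zero, for the constant family with fibre $X$.

By Lemma \ref{connect}, some chain with types in $A$ smooths to a very free curve. Sliding its nodes to one general point shows that some word with types in $A$ is very free. We may assume that every type of $A$ occurs in it. Let $G'$ be the sum of its monodromy conjugates.

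The class of $G'$ is positive on every effective divisor of $X$. So the open set $X^+$ swept out by the very free deformations of $G'$ has complement of codimension at least two. In particular $b$ has a representative in $X^+$.

Apply Proposition \ref{graft} to $X^+\times\PP^1$. After inverting $G'$, the monoid of based curves in $X^+$ becomes the group $\pi_2(X^+)$. Hence $b+b'$ is a multiple of $G'$ for some $b'$.
\end{proof}

\section{Homological stability}\label{s5}

Fix $c$, and take $k\ge c$ so large that Lemma \ref{mono} and Proposition \ref{free}(1) apply. In this section $q<c$.

\subsection{Gathering small curves}
Let $\mathbf u=(u_a)$ be a family of integers indexed by the types. Let $C_{\mathbf u}$ be the space of interior points of $\sM^{[p]}$, of any multidegree, together with $u_a$ unordered points labelled by $\sW_a$, for each $a$. These points lie on the section component, and are distinct from each other and from its special points.

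Attaching the labels, with arguments given by the coordinate $z$, maps $C_{\mathbf u}$ to $\sM^{[p]}$. Let $I_{\mathbf u}$ be the image of $H_q(C_{\mathbf u})$.

\begin{lem}\label{gather}
Suppose $u_a\ge2c+4$. Then $I_{\mathbf u}\subset\sigma_bI_{\mathbf u-a}$ for every $b\in\cB$ of type $a$.
\end{lem}

\begin{proof}
By Lemma \ref{mono} we may restrict to sections with full monodromy. Forgetting the labels of type $a$ is a submersion. Its fibres are the spaces $\Conf_{u_a}(E)$, where $E$ is the pull-back of $\sW_a$ to a punctured sphere. The bundle $E$ is connected, and is trivial near the puncture $q_1$.

Add a point near $q_1$ with label near $b$. By Lemmas \ref{conf}(2) and \ref{fib}, this is onto on $H_q$. After attaching the labels, it becomes $\sigma_b$.
\end{proof}

\subsection{Finite generation}
To obtain bounds which are uniform in $\varphi$, we work in families. Let $B$ be the smooth scheme of finite type parametrising $\varphi$, $y$, a curve in each component of $\sW_{y_1}$, and a curve of $G$. Call a point of $B$ \emph{admissible} if $y$ is general with respect to $\varphi$.

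The unobstructed parts of our moduli spaces are smooth over $B$. So the groups $H_q(\sM^{[p]}_\delta)$ are the stalks of constructible sheaves on $B$. Their sum $\cH^{[p]}_q$ over all $\delta$ is a graded module over the polynomial ring on the finitely many $\sigma_b$ with $b$ small.

Call a graded module \emph{finite} if it has a finitely generated submodule with the same stalks at admissible points. Constructible sheaves form a noetherian category. By Hilbert's basis theorem, subquotients and extensions of finite modules are finite.

\begin{prop}\label{fg}
The module $\cH^{[p]}_q$ is finite for all $p$ and all $q<c$.
\end{prop}

\begin{proof}
We use induction on $q$, for all $p$ at once. Consider the spectral sequence of \eqref{res}. It filters the cokernel of $\cH_q^{[p+1]}\to\cH_q^{[p]}$ by subquotients of the relative homology in degree $q$ and of the modules $\cH^{[p+u]}_{q-u+1}$ with $u\ge2$.

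The relative homology is finite by Theorem \ref{lef}, because only finitely many non-empty $M_\delta$ have bounded dimension. The other modules are finite by induction. Iterating, we see that the cokernel of $\cH_q^{[p+u]}\to\cH_q^{[p]}$ is finite for every $u$.

Take $u$ large and consider a component of $\sM^{[p+u]}$. A small tree has a bounded number of nodes. So among the last $u$ nodes we can find $2c+4$ which are outermost, whose trees contain none of the first $p$ nodes, and whose trees smooth to curves of one type $a$.

Forget the other nodes among the last $u$. We land in a component of $\sM^{[p+2c+4]}$ whose interior is homotopy equivalent to a component of the ordered version of some $C_{\mathbf u}$. By Lemma \ref{gather}, the image of $\cH_q^{[p+u]}$ lies in $\sum_b\sigma_b\cH^{[p]}_q$ at admissible points.

Thus $\cH_q^{[p]}/\sum_b\sigma_b\cH_q^{[p]}$ is finite. The graded Nakayama lemma finishes the proof.
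\end{proof}

\begin{cor}\label{cone}
Every deep multidegree is the class of an element of $\cB$.
\end{cor}

\begin{proof}
Some $M_{\delta_0}$ is non-empty, by Proposition \ref{graft}. Then so is $M_{\delta_0+j[b]}$, for all $b\in\cB$ and all $j$. By Proposition \ref{fg} in degree zero, $[b]$ lies in the cone spanned by the types. This cone has full dimension, by Corollary \ref{face}.

If it were smaller than $\Eff(V)^\vee$, the types on one of its facets would form an interior set. By Corollary \ref{face}, every $[b]$ would then lie on that facet, which is absurd. So the classes of $\cB$ form a monoid which spans the polyhedral cone $\Eff(V)^\vee$ and generates the lattice. Such a monoid contains all deep lattice points.
\end{proof}

The corresponding statement for rays in the interior of the cone is proved in \cite{JLR}.

\subsection{Sections through general points}

\begin{prop}\label{general}
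For deep $\delta$ and $q<c$, the map $H_q(M_\delta)\to H_q(\Gamma_\delta(\varphi,y))$ is an isomorphism, for all $\varphi$ and all general $y$.
\end{prop}

\begin{proof}
\emph{Surjectivity.} Fix $\delta_0$. Via $\sigma_G^{-j}$, the images of the $H_q(M_{\delta_0+j[G]})$ form an increasing chain of constructible subsheaves of the local system $H_q(\Gamma_{\delta_0})$ on $B$. The chain is stationary. By Proposition \ref{graft}, its union is everything at admissible points. This gives surjectivity for one multidegree $\delta_1$. For deep $\delta$, apply some $\sigma_b$ with $[b]=\delta-\delta_1$, which exists by Corollary \ref{cone}.

\emph{Injectivity.} By Proposition \ref{graft}, the kernel $\mathcal K\subset\cH^{[0]}_q$ is the $\sigma_G$-power torsion. By Proposition \ref{fg} it is finite. So it is generated in finitely many multidegrees, and is killed by a single power $\sigma_G^j$.

For each interior set $A$, Corollary \ref{face} gives a word with types in $A$ of the form $jG+b'$. Let $L$ bound the lengths of these words.

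The space $\mathcal K_\delta$ is spanned by classes $\sigma_wh$, with $h$ a generator and $w$ a word. Such a class lies in $I_{\mathbf u}$, where $u_a$ is the number of letters of type $a$ in $w$. Let $A$ be the set of types with $u_a\ge L+2c+4$. If $A$ is not interior, then $d(\delta)$ is bounded. So for deep $\delta$ it is interior.

Applying Lemma \ref{gather} repeatedly, we get $\sigma_wh=\sigma_G^j\sigma_{b'}h'$ for some class $h'$. The stabilisation maps are invertible on continuous sections, so $h'\in\mathcal K$. Therefore $\sigma_wh=0$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
We prove by induction on $i$ that, for every $\sS$ and every sufficiently large fixed $m$,
\[
H_q\bigl(\Gamma_\delta(\varphi),M^m_\delta(\varphi)\bigr)=0\qquad(q\le i)
\]
for deep $\delta$ and all $\varphi$. Proposition \ref{free}(2) then extends this to $m\le\varepsilon d(\delta)$. The case $i=-1$ is trivial.

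Take $c=i+2$, and $k$ as above. For $m\ge\ell+k$, the evaluation map $M^m_\delta(\varphi)\to\prod_j\sX_{q_j}$ is smooth. On continuous sections it is a fibration. The fibres are the same spaces for the divisor $\sS+\sum q_j$. By induction, for large $m$ their relative homology vanishes in degrees $<i$.

For general $y$ it also vanishes in degree $i$, by Propositions \ref{general} and \ref{free}(1). The second part of Lemma \ref{fib} completes the induction. \qed

\section{The motivic Tamagawa number}\label{s6}

We return to $\sV\to\sC$, and put $\sC^\circ=\sC\setminus\Sigma$. Convergence in the weight topology is tested on the Hodge realisation $\chi$. So we work in the Grothendieck ring of mixed Hodge structures, completed in the direction of negative weights, and in its analogue over $\sC^\circ$.

Let $\Exp=\sum_j\mathrm{Sym}^j$, and let $\Log$ be its inverse. For a smooth variety $Y$, put
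\[
h(Y)=\sum_q(-1)^q[H_q(Y)]=\chi\bigl([Y]\LL^{-\dim Y}\bigr).
\]
The weights of $H_q(Y)$ are at most $-q$. Define $h(\sV/\sC^\circ)$ in the same way, using the homology of the fibres.

\subsection{The Euler product}
Let $x$ be a class over $\sC^\circ$. Write $1+xT$ as a product of relative Kapranov zeta functions in $T,T^2,\dots$. By Bilu's formula for iterated products \cite[\S3.9]{Bil}, the Euler product of $1+xT$ is the product of the corresponding absolute zeta functions. The Hodge realisation commutes with symmetric powers \cite{MSS}. Therefore
\[
\chi\Bigl(\prod_{p\in\sC^\circ}(1+x_p)\Bigr)=\Exp\chi_c\bigl(\sC^\circ,\Log(1+\chi(x))\bigr),
\]
provided that the stalks of $\chi(x)$ have weights at most $-3$.

We apply this with $1+x=(1-\LL^{-1})^r[\sV]\LL^{-n}$. We have $\Log(1-\LL^{-1})=-\LL^{-1}$, and
\[
\Exp\bigl([\sC^\circ]\LL^{-1}-1\bigr)=\frac{[\Pic^0\sC]\LL^{-g}}{1-\LL^{-1}}\,(1-\LL^{-1})^{|\Sigma|}.
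\]
It follows that
\begin{equation}\label{tau}
\chi(\tau(\sV\mid W))=\LL^{(1-g)n}\,\Exp(\Xi)\prod_{p\in\Sigma}\chi(\mu_p(W_p)),
\quad\text{where }\ \Xi=\chi_c\bigl(\sC^\circ,\Log h(\sV/\sC^\circ)\bigr)-r.
\end{equation}

\subsection{The class of a fibre}

\begin{prop}\label{hodge}
Let $M=M^m_\delta(\varphi)$ be smooth, and suppose that $M\to\Gamma_\delta(\varphi)$ is an isomorphism on homology in degrees at most $i+1$. Then $h(M)\equiv\Exp(\Xi)$ modulo weights at most $-i$.
\end{prop}

\begin{proof}
We use the $\infty$-categorical six functors for mixed Hodge modules \cite{Tub}. Let $f$ be a smooth morphism with connected fibres and a section. Then $f_\sharp\QQ=\QQ\oplus\overline C$ is a coaugmented cocommutative coalgebra.

Let $\mathfrak p(f)$ be its derived primitives, viewed as a tower with layers $\mathrm{Lie}_j(\overline C[-1])[1]$. For the morphisms considered here, the $j$-th layer has stalks of weight at most $-j$. So the tower has a class in the completed ring. By the Poincar\'e--Birkhoff--Witt identity, this class is $\Log[f_\sharp\QQ]$. Topologically, the homology of the tower is dual to the generators of the minimal model of the fibre. For nilpotent fibres it is the rational homotopy \cite{Sul}.

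Let $\pi:\sV'\to\sC$ be the dilatation of the smooth locus of $\sV$ at the points $\varphi(p)$, $p\in\Sigma$. Its fibres over $\Sigma$ are affine spaces, and every section in $M$ lifts to it. Choose $s\in M$ as base point. The evaluation $M\times\sC\to\sV'$ is a pointed morphism over $\sC$. It induces a map
\[
\mathfrak p(M)\longrightarrow R\Gamma(\sC,\mathfrak p(\pi))=R\Gamma_c(\sC^\circ,\mathfrak p(\pi))
\]
compatible with Hodge structures.

Topologically this map factors through $\mathfrak p(\Gamma_\delta(\varphi))$. By the theorem of Sullivan and Haefliger \cite{Sul,Hae}, the space $\Gamma_\delta(\varphi)$ is nilpotent, and evaluation identifies its rational homotopy with the homology of the right-hand side in positive degrees. In degree zero the right-hand side has homology $H^2_c(\sC^\circ,\QQ(1)^r)=\QQ^r$.

By hypothesis, $M$ and $\Gamma_\delta(\varphi)$ have the same minimal model in degrees at most $i$. So our map is an isomorphism in homological degrees $1,\dots,i-1$. In degrees at least $i$, both sides have weights at most $-i$. Taking classes gives $\Log h(M)\equiv\Xi$. Now apply $\Exp$.
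\end{proof}

\subsection{Proof of Theorem \ref{A}}
Choose $\sS$, of degree $\ell$, so that $W$ is defined by jets on $\sS$. By additivity we may assume that these jets form a smooth connected variety $W'$, on which $\epsilon=\sum_p\epsilon_p$ is constant.

Fix $i$, let $\delta$ be deep, and let $M$ be the space in the theorem. The restriction map $M\to W'$ is smooth, with fibres $M^{m(\delta)}_\delta(\varphi)$ of dimension
\[
\delta\cdot\omega_V^{-1}-\epsilon+n(1-g)-n\ell.
\]
By Theorem \ref{C}, the homology sheaves of its fibres in degrees at most $i+1$ are the local systems $H_q(\Gamma_\delta(\varphi))$.

These local systems have unipotent monodromy. Indeed, the fibrewise Postnikov tower of $\sV$ over $\sC^\circ$ builds $\Gamma_\delta(\varphi)$ from the groups $H^*_c(\sC^\circ,\pi_j(\sV_p))$, and loops in $W'$ act trivially on these groups.

The weight-graded pieces are polarisable variations of Hodge structure, so their monodromy is also semisimple. It is therefore trivial, and these variations are constant. The Leray spectral sequence and Proposition \ref{hodge} give
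\[
h(M)\equiv h(W')\Exp(\Xi)
\]
modulo weights at most $-i$. Consequently
\[
\chi\bigl([M]\LL^{-\delta\cdot\omega_V^{-1}}\bigr)\equiv\LL^{(1-g)n}\,\Exp(\Xi)\,\chi\bigl([W']\LL^{-n\ell-\epsilon}\bigr)
\]
modulo weights at most $-i+O(1)$. By \eqref{tau}, the right-hand side is $\chi(\tau(\sV\mid W))$. Since $i$ is arbitrary, the theorem follows. \qed

\end{document}
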